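# The finite-size correction to the Parisi formula has exponent 4/5

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the zero-field Sherrington–Kirkpatrick model at every fixed $\beta>1$, we prove that the logarithm of the partition function lies $N^{1/5+o(1)}$ below its Parisi value, in expectation and with high probability. The free energy per spin therefore converges at rate $N^{-4/5+o(1)}$. This disproves the predicted rate $N^{-2/3}$.

## 1. Introduction

Let $W$ be an $N\times N$ GOE matrix with off-diagonal variance $1/N$, and put
$$F_N=\log\Big(2^{-N}\sum_{\sigma\in\{\pm1\}^N}e^{\beta\sigma^TW\sigma/2}\Big).$$
By Guerra [Gu] and Talagrand [T1], $F_N/N$ converges to the Parisi value $\mathcal P_*$. The next question is the size of $F_N-N\mathcal P_*$.

Du and Huang [DH] found the second-order behaviour of $F_N$ at $\beta=1$. Cheng, Liu, Shao and Xu [CLSX] found it in the critical window and in a supercritical range with $\beta_N-1=o(N^{-1/4})$. For fixed $\beta>1$ there are two contributions: the fluctuation $F_N-\mathbb EF_N$ and the deficit
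$$D_N=N\mathcal P_*-\mathbb EF_N\ge0 .$$

**Previous results.** Aronow and Lopatto [AL] proved
$$cN^{1/12}\le D_N\le CN^{1/3},\qquad cN^{4/15}\le\operatorname{Var}F_N\le CN^{7/15}.$$
The fluctuation scale, predicted to be $N^{1/6}$, has since been determined in work of OpenAI, as reported in [DH, §1]. We do not use that work. Fluctuations of that size give $D_N\ge N^{1/6-o(1)}$ through the convexity argument at the end of Section 5.

The usual prediction in physics is $D_N\asymp N^{1/3}$. It rests on simulations [Bi] and on a replica argument [ABMM], and it would make the upper bound of [AL] sharp. Parisi, Sarra and Talamanca [PST] obtained a per-spin exponent close to $0.8$ in an approximation that neglects transverse fluctuations. We show that this is the true exponent.

**Theorem 1.** *For every fixed $\beta>1$,*
$$D_N=N^{1/5+o(1)},\qquad\text{and}\qquad \frac{N\mathcal P_*-F_N}{D_N}\to1\ \text{ in }L^2 .$$

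Thus, throughout the low-temperature phase, the second-order term of $F_N$ is deterministic and polynomially larger than the fluctuations.

The exponent is universal. Suppose the standardized entries are independent, match the first three Gaussian moments, and have bounded average fourth moment. By [CLSX, Proposition 3.2], $\mathbb E\varphi((F_N-a_N)/s_N)$ then changes by at most $C\sum_{r=1}^5s_N^{-r}\|\varphi^{(r)}\|_\infty$ when $s_N\ge1$. Taking $\varphi$ to approximate the identity, and then to be a smooth cutoff, gives $N\mathcal P_*-F_N=N^{1/5+o(1)}$ in expectation and with high probability for such disorder too.

**Idea of the proof.** Using $k$ levels of replica symmetry breaking costs $Nk^{-4}$ in the Parisi functional. Each level costs about one unit in Guerra's interpolation, provided its overlaps form a narrow cluster. The two costs balance at $k=N^{1/5}$.

From [AL] we take three ideas: minimizing the finite-$N$ functional along the interpolation, applying the Brascamp–Lieb inequality conditionally on the spins, and comparing an overlap with averages over neighbouring levels. Our main new tool is a cavity equation whose irregular error has the size of the *third* moment of the overlap fluctuation (Proposition 7).

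For the upper bound we charge a price for each level and use this equation to show that few levels are wide. For the lower bound we use it to show that the overlap responds to short-wavelength perturbations, which forces it to fluctuate.

**Conventions.** Constants $c,C$ may depend on $\beta$. We write $X\prec Y$, or $X=O_\prec(Y)$, if for every $\eta>0$ we have $|X|\le N^\eta Y$ for large $N$, uniformly in the interpolation parameters. TV denotes total variation.

## 2. The scalar problem

A *profile* is the distribution function $x$ of a probability measure on $[0,1]$. Define
$$\partial_q\psi=-\tfrac{\beta^2}2(\psi_{yy}+x\psi_y^2),\qquad\psi(1,y)=\log\cosh y,\qquad \mathcal P(x)=\psi(0,0)-\tfrac{\beta^2}2\int_0^1qx(q)\,dq .$$
Let $x_*$ be the minimizer, so that $\mathcal P_*=\mathcal P(x_*)$. Evaluate derivatives of $\psi$ along $dy_q=\beta^2x\psi_y\,dq+\beta\,d\mathsf b_q$, where $y_0=0$ and $\mathsf b$ is a Brownian motion. Set $G_x(q)=\mathbb E\psi_y^2-q$.

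The following two facts are standard; see [AC1, AC2, JT] and [Lo, §2].

**(S1)** $\mathcal P$ is convex, with gradient $\frac{\beta^2}2G_x$. We have $G_x(0)=0$, $G_x'=\beta^2\mathbb E\psi_{yy}^2-1$, and almost everywhere
$$G_x''=A_x-xB_x,\qquad A_x=\beta^4\mathbb E\psi_{yyy}^2,\qquad B_x=2\beta^4\mathbb E\psi_{yy}^3\ge c .$$

**(S2)** The $y$-derivatives of $\psi$ are bounded uniformly in $x$. Let $e_x(q)$ be the expectation of a polynomial in them. Then $\|e_x-e_{\tilde x}\|_\infty\le C\|x-\tilde x\|_1$, and $e_x'=e_x^0+xe_x^1$ with $e^0,e^1$ of the same kind.

We also use two recent structural results.

**(S3)** The measure $dx_*$ has support $[0,q_\beta]$, with $q_\beta>0$, and a smooth density on $[0,q_\beta)$ [Lo, Theorem 1.1]. In particular $G_{x_*}=0$ on $[0,q_\beta]$. Moreover $x_*(q)\ge4c_0q$ for some $c_0>0$ [AL, §1.2, Step 4].

Part (a) of the next lemma is from [AL].

**Lemma 2.** *(a) For small $t>0$, $\mathcal P(x_*\vee t)\le\mathcal P_*+Ct^5$.*

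*(b) If $x(r)\le c_0r$, then $\mathcal P(x)\ge\mathcal P_*+cr^5$.*

*Proof.* (a) The function $h=(t-x_*)_+$ is supported in $[0,Ct]$. On that interval $|G'_{x_*+h}|\le Ct^2$ by (S2) and (S3), so $|G_{x_*+h}|\le Ct^3$. By convexity, the increase of $\mathcal P$ is at most $C\int hG_{x_*+h}\le Ct^5$.

(b) The control representation [AC2] is
$$\psi(0,0)=\sup_n\mathbb E\Big[\log\cosh\Big(\beta^2\!\int xn\,dq+\beta\mathsf b_1\Big)-\tfrac{\beta^2}2\int xn^2dq\Big].$$
Insert the martingale control $n=\psi_y$ that is optimal for $x_*$. Put $h=x-x_*$, $\hat h(q)=\int_q^1h$, and $Z=\beta^2\int hn\,dq=\beta^3\int\hat h\,\psi_{yy}\,d\mathsf b$. Since $|Z|\le\beta^2$, Taylor's formula gives
$$\mathcal P(x)-\mathcal P_*\ge\tfrac{\beta^2}2\int hG_{x_*}+c\,\mathbb E[Z^2/\cosh^2y_1].$$
The first term is nonnegative by optimality of $x_*$. Also $\mathbb EZ^2\ge c\|\hat h\|_2^2$ and $\mathbb E[Z^2\cosh^2y_1]\le C\|Z\|_4^2\le C\|\hat h\|_2^2$. By Cauchy–Schwarz, the second term is at least $c\|\hat h\|_2^2$. Finally, $h\le-c_0r$ on $[r/2,r]$, so $\|\hat h\|_2^2\ge cr^5$. ∎

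Fix nondegenerate closed intervals $J\subset J_1\subset J_2\subset(0,q_\beta)$, each in the interior of the next, with $x_*'>0$ on $J_2$. Let $q_u^*$ be the quantile function of $x_*$.

## 3. Interpolation and concentration

### 3.1 Setup

Take $x_0\in[N^{-1},N^{-1/20}]$ and a positive measure $\mu$ on $[0,1]$ of mass $1-x_0$. Put $x(q)=x_0+\mu[0,q]$, with quantile function $q_u$. Integrals in $u$ run over $(x_0,1)$ unless stated otherwise.

For $\epsilon\in[0,1]$ set $s=1-\epsilon$ and $M=N\epsilon$. On $[0,1]\times\mathbb R^N$ solve
$$\partial_q\Phi=-\tfrac{\epsilon\beta^2}2(\Delta\Phi+x|\nabla\Phi|^2),\qquad\Phi(1,y)=\log\Big(2^{-N}\sum_\sigma e^{\sqrt s\beta\sigma^TW\sigma/2+\sigma\cdot y}\Big).$$
Define
$$g_\epsilon(\mu)=\frac1{x_0}\log\mathbb Ee^{x_0\Phi(0,0)}-\frac{\beta^2M}2\int_0^1qx\,dq,\qquad K(t)=\frac1t\log\mathbb Ee^{tF_N}.$$
Then $g_1(\mu)=N\mathcal P(x)$ and $g_0(\mu)=K(x_0)\ge\mathbb EF_N$.

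The associated probability law is as follows. Tilt $W$ by $e^{x_0\Phi(0,0)}$. Run $dY=\epsilon\beta^2x\nabla\Phi\,dq+\beta\sqrt\epsilon\,d\mathsf B$ from $Y_0=0$. Sample $\sigma$ from the Gibbs weights in $\Phi(1,Y_1)$.

Let $\mathcal F_q$ be generated by $W$ and $(Y_r)_{r\le q}$, and set
$$m_q=\mathbb E[\sigma|\mathcal F_q]=\nabla\Phi(q,Y_q),\qquad\Sigma_q=\operatorname{Cov}(\sigma|\mathcal F_q),\qquad H_q=\nabla^2\Phi(q,Y_q),$$
$$S_q=|m_q|^2/N,\qquad p(q)=\mathbb ES_q .$$
We have $p(0)=0$ by symmetry, and $p(1)<1$. Itô's formula gives
$$x(q)\Sigma_q\preceq H_q\preceq\Sigma_q,\qquad p'(q)=\epsilon\beta^2\,\mathbb E\operatorname{tr}H_q^2/N. \tag{1}$$
The functional $g_\epsilon$ is convex in $x$, with gradient $\frac{\beta^2M}2(p(q)-q)$.

Under $\mathbb E_u$, let $R$ be the overlap of two copies of $\sigma$ that are conditionally independent given $\mathcal F_{q_u}$. With all processes evaluated at $q_u$, define
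$$\pi(u)=p(q_u),\qquad T_u=S_{q_u}-\pi(u),\qquad v(u)=\mathbb ET_u^2,$$
$$b(u)=\mathbb E_u(R-S)^2=N^{-2}\mathbb E[\operatorname{tr}\Sigma^2+2m^T\Sigma m],\qquad\rho(u)=N^{-2}\mathbb E\operatorname{tr}(\Sigma H).$$
Guerra's identity reads
$$\partial_\epsilon g_\epsilon(\mu)=\tfrac{\beta^2N}4\mathcal R,\qquad\mathcal R=\int\big[(\pi(u)-q_u)^2+v(u)+b(u)\big]du. \tag{2}$$
See [Gu, AC2, AL] for these formulas. At fixed $N$, the objects above depend continuously on $\mu$. We may therefore prove exact identities and inequalities for finitely supported $\mu$ and pass to the limit.

### 3.2 Averages of the overlap

Put $\tilde\rho=C(\rho\log^2N+N^{-2})$ with $C$ large.

**Lemma 3.** *For every bounded deterministic $f$, $\ \mathbb E(\int fT\,du)^2\le\int f^2\tilde\rho\,du$.*

*Proof.* By Girsanov's theorem, the density of $(\sigma,W,Y)$ relative to the untilted product law is proportional to
$$\exp\Big(\sqrt s\beta\sigma^TW\sigma/2+\sigma\cdot Y_1-\int\Phi(q_u,Y_{q_u})\,du\Big). \tag{3}$$
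Given $\sigma$, let $V$ be the negative log-density of the finitely many Gaussian coordinates involved.

Put $Z_u=|\sigma-m_{q_u}|^2/N$. The function $\Phi$ is jointly convex in $(y,W)$. For any directional derivative $\partial$, Cauchy–Schwarz therefore gives
$$\Big(\partial\!\int fZ\,du\Big)^2\le\Big(\frac4{N^2}\int f^2(\sigma-m)^TH(\sigma-m)\,du\Big)\,\partial^2V .$$
Apply the Brascamp–Lieb inequality [BL], which states that $\operatorname{Var}O\le\mathbb E\sup_\partial(\partial O)^2/\partial^2V$. By sign symmetry, $\mathbb E[Z_u|\sigma]$ does not depend on $\sigma$. We obtain the estimate of [AL],
$$\operatorname{Var}\int fZ\,du\le4\int f^2\rho\,du. \tag{4}$$

It remains to pass from $Z$ to $T$. Write $\mathbb E^u=\mathbb E[\,\cdot\,|\mathcal F_{q_u}]$ and $\mathbb E^{x_0}=\mathbb E$. Let $u_k$ be the left endpoint of the level-$k$ dyadic subinterval of $(x_0,1)$ containing $u$. Take $2^n\asymp N^2$. Then
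$$-T_u=\sum_{k=1}^n(\mathbb E^{u_k}-\mathbb E^{u_{k-1}})Z_u+(\mathbb E^u-\mathbb E^{u_n})Z_u .$$
Integrate against $f$. In each of the $n+1$ terms, different dyadic intervals contribute orthogonal martingale differences. By (4), each of the first $n$ terms has second moment at most $4\int f^2\rho$. The last has second moment at most $C2^{-n}\int f^2$. ∎

### 3.3 Regular measures

Call $a\in[0,1)$ *stable* if $p(a)\le2a$ and
$$\int_a^y(p(q)-p(a))\,dq\le2(y-a)^2\qquad\text{for all }y\in[a,1].$$
Then $p'(a)\le4$. Since $p$ is monotone, also $p(y)\le Cy$ for $y\ge a$.

**Lemma 4.** *Let $\lambda,c\in[0,1]$, and let $\Upsilon\le0$ satisfy $\Upsilon(0)=\Upsilon(1)=0$ and $|\Upsilon'|\le1$. Suppose $a$ minimizes on $[0,1]$ a function with derivative $q-p(q)+\lambda(q-c)+\Upsilon(q)$. Then this derivative vanishes at $a$, and $a$ is stable.*

*Proof.* The derivative is nonpositive at $0$ and positive at $1$. So $a<1$ and the derivative vanishes at $a$, which gives $p(a)\le2a$. Its integral over $[a,y]$ is nonnegative, which gives the other condition. ∎

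Call $(\epsilon,\mu)$ *regular* if $M\ge1$ and $\mu=\mu'+\mu''$, where $\mu'\ge0$ is carried by stable points and one of the following holds.

- **(R1)** $\mu''=0$.
- **(R2)** $M\ge\sqrt N$, $\ 0\le\mu''\le2x_*'1_{J_1}dq$, and $\int[(q_u-q_u^*)^2+(\pi(u)-q_u^*)^2]du\le M^{-2/3}$.

Under (R2), the set $\{u:q_u\in J_1\}$ lies within $o(1)$ of $x_*(J_1)$. For a regular pair and an interval $I$, (1) gives
$$\int_Iu\rho\,du\le\frac CM\big(|I|+\operatorname{osc}_I\pi\big). \tag{5}$$
The second term is needed only under (R2), and only when $I$ meets that set. In particular, $\int\tilde\rho\prec1/M$.

**Lemma 5.** *For a regular pair, $\int ub(u)\,du\prec1/M$.*

*Proof.* By (1), $ub\le\rho+2N^{-2}\mathbb E\,m^THm$. The region $q\le2N^{-3}$ contributes $O(N^{-2})$ to the last term, since $p'\le CN$ and $\|H\|\le N$.

Take a dyadic $r\ge N^{-3}$ with $\mu[r,2r]>0$. Let $f$ be piecewise linear, equal to $1$ on $[r,2r]$ and to $0$ outside $[r/2,3r]$. Put $\xi=m_{3r}$ if $3r\le1$, and $\xi=\sigma$ otherwise. Regularity gives $\mathbb E|\xi|^2\le CNr$.

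Let $\partial$ be differentiation along the shift $Y_q\mapsto Y_q+tf(q)\xi$. This shift leaves $\xi$ unchanged, so integration by parts gives
$$(\mathbb E\,\partial O)^2\le\operatorname{Var}(O)\,\mathbb E(\partial V)^2=\operatorname{Var}(O)\,\mathbb E\,\partial^2V .$$
Choose $O=\int fS\,d\mu$, and set $\mathfrak a=N^{-2}\int f^2\,\mathbb E\,m^THm\,d\mu$. The martingale property gives $\mathbb E\,\partial O=2N\mathfrak a$. By (3),
$$\mathbb E\,\partial^2V\le\frac{\mathbb E|\xi|^2}{\beta^2\epsilon}\int f'^2dq+\int f^2\,\mathbb E\,\xi^TH\xi\,d\mu\le N^2\Big(\frac CM+\mathfrak a+\int\rho\Big).$$
Lemma 3 now yields $4\mathfrak a^2\le(\int\tilde\rho)(C/M+\mathfrak a+\int\rho)$. Hence $\mathfrak a\prec1/M$. Sum over $r$. ∎

Set $\kappa(u)=b(u)+\mathbb E|T_u|^3$.

**Lemma 6.** *Let $(\epsilon,\mu)$ be regular.*

*(a) Under (R1), if $I\subset[t,2t]\cap(x_0,1)$ is an interval on which $\pi$ has mean $\bar\pi_I$, then*
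$$\int_Iv\le C\int_I(\pi-\bar\pi_I)^2+O_\prec\Big(\frac1{Mt}\Big).$$

*(b) $\int u\kappa(u)\,du\prec1/M$.*

*Proof.* For $u<u'$ we have $S_{q_{u'}}-S_{q_u}\ge2m_{q_u}\cdot(m_{q_{u'}}-m_{q_u})/N$. The right side has second moment at most $2b(u)$.

Let $h\le\frac12\min(u-x_0,1-u)$ and $\omega(u,h)=\pi(u+h)-\pi(u-h)$. Compare $S_{q_u}$ with its averages over $[u,u+h]$ and $[u-h,u]$. Lemma 3 gives
$$\mathbb E\big(|T_u|-\omega(u,h)\big)_+^2\le C\Big[b(u)+\frac1h\int_{u-h}^ub+\frac1{h^2}\int_{u-h}^{u+h}\tilde\rho\Big]. \tag{6}$$

(a) Take $h=\frac12\operatorname{dist}(u,\partial I)$. The maps $u\mapsto u\pm h$ are bi-Lipschitz on $I$, so $\int_I\omega^2\le C\int_I(\pi-\bar\pi_I)^2$. The $b$ terms integrate to at most $C\int_Ib\prec1/(Mt)$. The last term is $O_\prec(1/(Mth))$ by (5). Integrate it where $h\ge N^{-2}$, and use $v\le1$ elsewhere.

(b) It suffices to prove $r^3\int u\,\mathbb P(|T_u|>2r)\,du\prec1/M$ for dyadic $r\in[M^{-1/3},1]$.

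Fix a small constant $c_1$. Let $h_r(u)$ be the largest admissible dyadic $h\le c_1r$ with $\omega(u,h)\le r$, or $0$ if there is none. Since $\int\omega(u,h)\,du\le2h$, we have $|\{h_r\le h\}|\le Ch/r$. We may therefore discard $\{h_r<N^{-2}\}$.

On each remaining set $\{h_r=h\}$, apply Chebyshev's inequality to (6). The $b$ terms and the first term of (5) contribute $O_\prec(1/M)$.

The second term of (5) contributes
$$O_\prec\big(r^3|U|\min\{1,(Mrh^2)^{-1}\}\big),$$
where $U\subset\{h_r=h\}$ is the set on which it is present. This suffices if $h>c_1r/2$. Otherwise $\omega(u,2h)>r$ on $U$.

In that case, take a grid of intervals $I$ of length $c_1r$. If $I$ meets $U$, then $o:=\operatorname{osc}_{3I}\pi>r$ and $|U\cap I|\le4ho/r$. The function $q^*$ is Lipschitz on $x_*(J_2)$, so it oscillates by at most $r/2$ on $5I$. Monotonicity of $\pi$ gives $\int_{5I}(\pi-q^*)^2\ge cr^2o$. Summing over $I$ gives $|U|\le Chr^{-3}M^{-2/3}$. The contribution is thus $O_\prec(M^{-2/3}(Mr)^{-1/2})=O_\prec(1/M)$. ∎

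## 4. The cavity equation

Put $Q(u)=s\pi(u)+\epsilon q_u$ for $u>x_0$, and $Q(u)=0$ otherwise. Let $\hat x$ be the profile with quantile function $Q$. Write
$$G=G_{\hat x},\qquad\gamma(u)=A_{\hat x}(Q(u))-uB_{\hat x}(Q(u)),\qquad\bar v=\int(v+b)\,du .$$

**Proposition 7.** *Let $(\epsilon,\mu)$ be regular, with $M\ge\sqrt N$ and $q_u\le C(u+N^{-1/20})$. For almost every $u>x_0$,*
$$G(Q(u))=\epsilon(\pi(u)-q_u)-\tfrac{s^2}2\gamma(u)v(u)+e_1(u)+e_2(u), \tag{7}$$
*where $\operatorname{TV}(e_1)\prec\bar v$ and $\int u|e_2|\,du\prec1/M$.*

We first record a decorrelation estimate.

**Lemma 8.** *For a regular pair, let $(X_u)$ be random variables on the same space as $(T_u)$. Suppose that $\|X_u\|_2\le\lambda$ and that $\sum_i\|X_{u_{i+1}}-X_{u_i}\|_2^2\le\lambda^2$ for every increasing sequence $(u_i)$. Then*
$$\int|\mathbb E\,T_uX_u|\,du\prec\lambda M^{-1/2}.$$

*Proof.* Let $f(u)$ be the sign of $\mathbb E\,T_uX_u$. Expand $X_u$ along the dyadic endpoints used in Lemma 3. By that lemma and Cauchy–Schwarz over the dyadic intervals, each level contributes at most $\lambda(\int\tilde\rho)^{1/2}$. The remainder after $n$ levels contributes at most $2^{-n/2}\lambda$. ∎

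*Proof of Proposition 7.* Fix a small $\eta>0$ and an even $k\ge1/\eta$. Constants in this proof may depend on $k$.

**Step 1: adding a spin.** Take a Ruelle cascade whose overlap $u_{ab}$ is uniform on $[0,1]$, and a new spin $\tau=\pm1$. Put $\delta_{ab}=(R_{ab}-\pi(u_{ab}))1_{u_{ab}>x_0}$. For $t\in[0,1]$, let $\nu_t$ be the averaged Gibbs measure of the Gaussian Hamiltonian with covariance
$$\beta^21_{u_{12}>x_0}\Big[\tfrac{sN}2R_{12}^2+\epsilon Nq_{u_{12}}R_{12}+\tau_1\tau_2\big(Q(u_{12})+ts\delta_{12}\big)\Big].$$
We use three standard properties of cascades [BS, Pa, T2].

- The law of the genealogical tree of finitely many replicas does not depend on $t$. For each tree shape, the heights of the branch vertices have a monomial density on the set of compatible heights.
- Under $\nu_0$, given the tree, the $\sigma$'s and the $\tau$'s are independent. They are generated by running along the tree the process of §3.1 and the scalar process for $\hat x$, respectively. At a vertex of height $u>x_0$, these split into conditionally independent copies at times $q_u$ and $Q(u)$. Copies that split below $x_0$ are independent.
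- For a bounded function $f$ of $n$ replicas, with $X_{ab}=\tau_a\tau_b\delta_{ab}$,
$$\frac d{dt}\nu_t(f)=s\beta^2\nu_t\Big(f\Big[\sum_{a<b\le n}X_{ab}-n\sum_{a\le n}X_{a,n+1}+\tfrac{n(n+1)}2X_{n+1,n+2}\Big]\Big). \tag{8}$$

At $t=1$ the $N+1$ spins are exchangeable. Hence, for bounded $\varphi$ supported in $(x_0,1)$,
$$\nu_1\big(\varphi(u_{12})(\tau_1\tau_2-\pi(u_{12})-\delta_{12})\big)=0 .$$
Expand this at $t=0$ to order $k-1$. By (8), Hölder's inequality and Gronwall's lemma, the remainder is at most $C\|\varphi\|_\infty\int\mathbb E_u\delta^k\,du$.

The function $\mathbb E_uR^k=N^{-k}\mathbb E|\mathbb E[\sigma^{\otimes k}|\mathcal F_{q_u}]|^2$ is nondecreasing in $u$. Also $\mathbb E_u\delta^k\le C\mathbb E_uR^k$. Bound the region $u\le N^{-\eta}$ by the region $[N^{-\eta},2N^{-\eta}]$, where $\pi\le CN^{-\eta}$. Lemma 6(b) gives
$$\int\mathbb E_u\delta^k\,du\le CN^{-k\eta}+C\int_{N^{-\eta}}^1\kappa\le N^{2\eta}/M .$$
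Since $\varphi$ is arbitrary, the remainder has at most a constant times this $L^1$ norm as a function of $u=u_{12}$. It goes into $e_2$.

The term with no factor $\delta$ is
$$\nu_0(\tau_1\tau_2\mid u)-\pi(u)=G(Q(u))-\epsilon(\pi(u)-q_u).$$
Terms with one factor vanish, since $\delta_{ab}$ is centered given the tree. Every other term is a finite sum, over tree shapes, of expressions
$$\int w(u,z)\,\mathbb E_{u,z}[\delta_{a_1b_1}\cdots\delta_{a_jb_j}]\,dz,\qquad j\ge2. \tag{9}$$
Here $u$ is the height of the vertex $o$ at which replicas 1 and 2 separate, and $z$ lists the other heights. Up to a constant, $w$ is the tree density times a correlation of $\tau$'s.

Call a factor $\delta_{ab}$ *local* if $a$ and $b$ separate at $o$. A factor at height $u'$ splits as $T_{u'}+\delta^\perp$, where $\delta^\perp$ is centered given the path to its vertex and has second moment $b(u')$. The third and fourth absolute moments of the factor are at most $C\kappa(u')$. Lemma 6(b) and Hölder's inequality give
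$$\int\kappa^{1/2}\prec M^{-1/2},\qquad\int\kappa^{1/3}\prec M^{-1/3}. \tag{10}$$

**Step 2: dependence on $u$.** Fix $z$, so that $u$ ranges over an interval. No nonlocal factor involves two different child subtrees of $o$. Let $\Pi_i$ be the product of the nonlocal factors involving the $i$th child subtree, and let $\Pi_0$ be the product of the remaining nonlocal factors.

Condition on everything outside the branch that leads through $o$, and continue that branch as a single path. Let $\Pi_i(u)$ be the conditional mean of $\Pi_i$ when its subtree starts from the state of this path at height $u$. By the Markov property, the $\Pi_i(u)$ are bounded martingales. The conditional mean of the product of all nonlocal factors is
$$X_u=\Pi_0\prod_{i\ge1}\Pi_i(u).$$
In an increment of this product, the terms linear in martingale increments have mean zero. Cauchy–Schwarz therefore gives
$$\operatorname{TV}(u\mapsto\mathbb EX_u)\le C\sum_{i\ne i'}\|\Pi_i\|_2\|\Pi_{i'}\|_2, \tag{11}$$
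where the sum is over nonempty products. The same argument for the $\tau$'s shows that $w(\cdot,z)$ is bounded and has bounded variation, uniformly in $z$.

**Step 3: no local factor.** By (11), the integrand of (9) has supremum and total variation at most $C\sum_i(v+b)(z_i)$. Heights below $x_0$ are omitted from such sums. These terms form $e_1$.

**Step 4: one local factor and at least two others.** Put $\lambda=C\sum_i\kappa(z_i)^{1/2}$. The product of the nonlocal factors has $L^2$ norm at most $\lambda$. So the part $\delta^\perp$ of the local factor contributes at most $C\lambda\kappa(u)^{1/2}$.

For the part $T_u$, we check that $X_u$ satisfies the hypothesis of Lemma 8. If only one $\Pi_i$ is nonempty, then $X$ is a martingale with $L^2$ norm at most $\lambda$. Otherwise, bound each increment of $X$ by a sum of terms $C|\Delta\Pi_i|\sup_u|\Pi_{i'}(u)|$ with $i'\ne i$ and both products nonempty. The inequalities of Burkholder and Doob bound the sum of squared $L^2$ increments by $C\sum\|\Pi_i\|_4^2\|\Pi_{i'}\|_4^2\le\lambda^2$.

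Extend $X$ by zero outside its interval. Lemma 8 and (10) show that these terms have $L^1(du)$ norm $O_\prec(1/M)$.

**Step 5: one local factor and one other.** Let the other factor have height $z'$, and fix the remaining heights. Expand $(T_u+\delta^\perp)(T'_{z'}+\delta'^\perp)$.

The product $\delta^\perp\delta'^\perp$ has mean at most $\sqrt{\kappa(u)\kappa(z')}$ in absolute value. For $T_u\delta'^\perp$, apply Step 2 to $\delta'^\perp$ and use Lemma 8 with $\lambda=C\kappa(z')^{1/2}$. For $\delta^\perp T'_{z'}$, exchange the roles of the two vertices.

In $T_uT'_{z'}$, the two paths either coincide or split at a third vertex of fixed height. Their joint law thus does not depend on $(u,z')$. Set $X_u=\int w(u,z)T'_{z'}\,dz'$. By Lemma 3 and the bounded variation of $w$, Lemma 8 applies with $\lambda^2=C\int\tilde\rho$.

By (10), all four contributions have $L^1(du)$ norm $O_\prec(1/M)$.

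**Step 6: at least two local factors.** Terms with three or more local factors are $O(\kappa(u))$. Terms with two local factors and a nonlocal one are $O(\kappa(u)^{2/3}\int\kappa^{1/3})=O_\prec(\kappa(u)+1/M)$. Both kinds go into $e_2$.

There remain the terms with exactly two factors, both local. For each of them $\mathbb E_{u,z}[\delta\delta]=v(u)+O(b(u))$. We compute the total coefficient of $v(u)$.

One contribution comes from the first derivative of $-\delta_{12}$. Given $u_{12}$, each of the pairs $13$ and $23$ is local with probability $1/2$, and $34$ is local with probability $1/3$. By (8), this contribution is a multiple of $1-2(\frac12+\frac12)+3\cdot\frac13=0$.

The other comes from the second derivative of $\tau_1\tau_2$, and involves only the one-spin model. We claim that it equals $s^2\gamma(u)/2$. Both sides are continuous in $Q\in L^1$ and in the splitting time $r$ assigned to $o$. So we may assume $Q(u-)<r<Q(u+)$.

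Redefine $Q$ to equal $r$ on $[u-h,u+h]$. The $r$-derivatives of the one-spin correlation $\nu_0(\tau_1\tau_2\mid u)$ are given by (8), with $s\delta_{ab}$ replaced by $1_{|u_{ab}-u|\le h}$. They are bounded uniformly in $h$. As $h\to0$, the correlation tends to $G(r)+r$, so its second derivative tends to $G''(r)=A_{\hat x}(r)-uB_{\hat x}(r)$. The indicators tend to the indicators of being local. This proves the claim, and (7) follows. ∎

## 5. The upper bound

Fix a small $\eta>0$, and set $L=N^\eta$ and $x_0=N^{-4/25}$. Thus $Nx_0^5=N^{1/5}$. Exponents of $L$ below are absolute constants.

### 5.1 A penalized interpolation

The *blocks* are the intervals $(t,2t]\cap(x_0,1)$ with $t=2^kx_0$. We partition the blocks into finitely many intervals $I$, called *cells*. Write $t_I$ for the left endpoint of the block containing $I$.

Fix a smooth nonincreasing $\chi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, with $\chi'^2\le C\chi$. For dyadic $r\in[x_0,1/4]$ put
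$$\theta_r=\Big(1-\frac{x_0+\int\chi(q/r)\,d\mu}{c_0r}\Big)_+,\qquad\Lambda_r=L^{-10}Nr^3\min(\epsilon,r^2)\,\epsilon^\eta,\qquad\Theta=\sum_r\Lambda_r\theta_r^2 .$$
For $\epsilon\in[1/N,1]$ define
$$f(\epsilon)=\min\Big\{g_\epsilon(\mu)+\sum_I\Big[\frac{L\log(e/\epsilon)}{t_I}+\frac{\beta^2}4\mathcal W_I\Big]-\Theta\Big\},\qquad\mathcal W_I=M\int_I(q_u-c_I)^2du .$$
The minimum is over $\mu$, the partition, and the centers $c_I\in[0,1]$. It exists by compactness, since the number of cells can be bounded. At a minimizer, $c_I$ is the mean of $q_u$ on $I$.

The price of a cell rises as $\epsilon$ falls, which will pay for its interpolation error. The term $\Theta$ compensates for measures with too little mass near zero.

Apply Lemma 2(b) at the largest $r$ with $\theta_r>0$ to bound $f(1)$. Use a point mass to bound $f(1/N)$. This gives
$$f(1)\ge N\mathcal P_*,\qquad f(1/N)\le K(x_0)+L^2/x_0. \tag{12}$$

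Fix $\epsilon$ and a minimizer. Let $\mu_I$ be the image of $du|_I$ under $u\mapsto q_u$. Vary $\mu_I$ linearly, keeping its mass fixed. Since monotone couplings minimize quadratic cost, the new value of $\sum\mathcal W_I$ is at most $M\sum\int(q-c_I)^2d\mu_I$. The first variation therefore shows that $\mu_I$ is carried by minimizers as in Lemma 4, with $\lambda=1$, $c=c_I$ and
$$\Upsilon(q)=\sum_r\frac{4\Lambda_r\theta_r}{\beta^2c_0Mr^2}\chi'(q/r).$$
Thus (R1) holds, and almost everywhere on $I$,
$$\pi(u)-q_u=q_u-c_I+\Upsilon(q_u). \tag{13}$$
Since $\int\chi(q/r)\,d\mu\le c_0r$ whenever $\theta_r>0$, we also have
$$|\Upsilon'|\le CL^{-10},\qquad M\int\Upsilon^2d\mu\le CL^{-10}\Theta. \tag{14}$$

Every cell satisfies $\mathcal W_I\le L^2/t_I$. To see this, split it according to the sign and dyadic size of $q_u-c_I$, grouping together all sizes below $1/N$. This creates $O(\log N)$ cells and replaces $\mathcal W_I$ by at most $\mathcal W_I/4+1$. Minimality gives the claim.

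Call $I$ *wide* if $\mathcal W_I\ge1/t_I$. Let $n_t$ be the number of wide cells in block $t$. The function $f$ is Lipschitz, and almost everywhere its derivative is that of the objective at a minimizer. So (2) gives
$$\epsilon f'(\epsilon)\le\tfrac{\beta^2}4\Big(M\mathcal R+\sum_I\mathcal W_I\Big)-L\sum_I\frac1{t_I}-\eta\Theta .$$
By (13), (14) and Lemmas 5 and 6(a),
$$M\mathcal R\le C\sum_I\mathcal W_I+CL^{-10}\Theta+O_\prec\Big(\sum_I\frac1{t_I}\Big).$$
Hence, for large $N$,
$$\epsilon f'(\epsilon)\le CL^2\sum_t\frac{n_t}t-\frac\eta2\Theta. \tag{15}$$

### 5.2 Counting wide cells

Let $r$ be the largest scale with $\theta_r\ge1/2$, or $r=x_0$ if there is none. For larger scales $r'$ we have $x(2r')\ge c_0r'/2$. Therefore
$$q_u\le C(u+r),\qquad\Delta:=\min(Mr^3,Nr^5)\le N^{1/5}+4L^{11}\Theta. \tag{16}$$
For block $t$, put $d=t+r$. A wide cell satisfies $1/(Mt)\le|I|(\operatorname{osc}_Iq)^2$. Summing cube roots and using Hölder's inequality gives
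$$n_t^3\le CMt^2d^2. \tag{17}$$
This bound alone leads to the exponent $1/3$. The cavity equation supplies a second bound.

**Lemma 9.** *If $M\ge N^{3/5}$ and $r\le\sqrt{x_0}$, then $n_t\le L^9(1+\sqrt{d/\epsilon})$.*

*Proof.* Proposition 7 applies. We first bound $\bar v$. Split a block into $O(j)$ intervals on which $\pi$ oscillates by at most $d/j$, where $j=\lceil(Mt^2d^2)^{1/3}\rceil$. By Lemmas 5 and 6(a), the block contributes $O_\prec(1/(Mt)+M^{-2/3}(d^2/t)^{1/3})$ to $\bar v$. Under our hypotheses this gives $\bar v\prec M^{-2/3}$.

Suppose the claimed bound fails, and put $\varsigma=L^{-10}$. On a cell write $z=q_u-c_I$. For some $w$, there are $n\ge n_t/L$ wide cells in the block on which the standard deviation of $z$ lies in $[w,2w]$. Each has $|I|\ge1/(4Mtw^2)$ and $\operatorname{osc}_Iq\ge w$. Consequently,
$$w\le Cd/n,\qquad M^{-1}\le4t^2w^2/n,\qquad M^{-2/3}\le Cwd/n .$$
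By Lemma 6(a) and (13), each also satisfies $\int_Iv\le L\int_Iz^2$.

Group these $n$ cells, in order, into runs of $2\lceil L\rceil+3$. By Markov's inequality, some run spans an interval $U$ with
$$|U|+\operatorname{osc}_Uq+\operatorname{osc}_UQ\le\bar\ell:=\frac{CLd}n,\qquad\operatorname{TV}_U(e_1)\le\frac{L^2}{nM^{2/3}},\qquad\int_U|e_2|\le\frac{L^2}{nMt}.$$
Since $d/n^2\le L^{-16}\epsilon$, it follows that, for each cell $I$ of this run,
$$\bar\ell^2\le\varsigma\epsilon,\qquad\operatorname{TV}_U(e_1)+\frac1{|I|}\int_I|e_2|\le\varsigma\epsilon w,\qquad\int_I|ze_2|\le\varsigma\epsilon\int_Iz^2. \tag{18}$$

Fix $u_0\in U$. The functions $A_{\hat x}$ and $B_{\hat x}$ are Lipschitz. So both $\gamma$ on $U$ and $G''$ on the convex hull of $Q(U)$ equal $\gamma(u_0)+O(\bar\ell)$. Put $\Gamma=|\gamma(u_0)|+\bar\ell$, and let $Q_I$ be the mean of $Q$ on $I$. Average (7) over a cell of the run. By (13), (14) and (18),
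$$G(Q_I)=\epsilon\Upsilon(c_I)+e_1(u_0)+O(\varsigma\epsilon w+L\Gamma w^2).$$

Let $I_1,I_2,I_3$ be the first, middle and last cells of the run. Their consecutive centers differ by at least $Lw$. The same holds for their means $Q_I$, up to a factor $1+o(1)$. Put $\ell=Q_{I_3}-Q_{I_1}\in[Lw,\bar\ell]$.

The two chord slopes of $G$ between these three means are $O(\varsigma\epsilon+\Gamma\ell/L)$. Their difference is $\frac\ell2(\gamma(u_0)+O(\bar\ell))$. Therefore
$$\Gamma\ell\le C\varsigma\epsilon,\qquad\text{and hence}\qquad|G'|\le C\varsigma\epsilon\quad\text{on }[Q_{I_1},Q_{I_3}].$$

Now multiply (7) by $z$ and integrate over $I_2$, where $\int z=0$ and $|z|\le2\ell$. The left side is $O(\varsigma\epsilon)\int z^2$. By (13) and (14), the first term on the right is $(1+o(1))\epsilon\int z^2$. The $\gamma v$ term is $O(L\Gamma\ell)\int z^2=o(\epsilon)\int z^2$. The two errors are $O(\varsigma\epsilon)\int z^2$ by (18). This is a contradiction. ∎

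### 5.3 Conclusion

We claim that every block satisfies
$$n_t/t\le L^C\big(N^{1/5}+N^{2/15}\Delta^{1/3}\big). \tag{19}$$
By (17), $n_t/t\le CM^{1/3}$ when $t\ge r$, and $n_t/t\le C(Mr^2/x_0)^{1/3}$ when $t<r$. Since $r\ge x_0$ and $x_0^{-5/2}=N^{2/5}$,
$$Mr^2/x_0\le N^{2/5}\Delta\qquad\text{if }\epsilon\le r^2\text{ or }r\ge\sqrt{x_0}. \tag{20}$$
This proves (19) when $r\ge\sqrt{x_0}$. It also proves (19) when $M\le N^{3/5}$, since then $\epsilon\le r^2$.

In the remaining case, multiply (17) by the square of the bound in Lemma 9, treating $d<\epsilon$ directly. This gives
$$n_t/t\le L^CN^{1/5}(d/t)^{3/5},$$
which suffices for $t\ge r$. For $t<r$ and $\epsilon\le r^2$, use (20). For $t<r$ and $\epsilon>r^2$, use $N^{2/15}\Delta^{1/3}=N^{1/5}(r/x_0)^{5/3}$. This proves (19).

Insert (19) and (16) into (15). Young's inequality gives $\epsilon f'\le L^CN^{1/5}$. Integrating and using (12),
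$$K(x_0)\ge N\mathcal P_*-L^CN^{1/5}.$$
On the other hand, (2) and Lemma 2(a) give $K(t)\le N\mathcal P_*+CNt^5$.

Because $F_N$ is a convex Lipschitz function of Gaussian variables, $K$ is convex [Ch]. Also $K(0)=\mathbb EF_N$ and $K'(0)=\frac12\operatorname{Var}F_N$. Hence $\mathbb EF_N\ge2K(x_0)-K(2x_0)$. Since $\eta$ was arbitrary,
$$D_N\le N^{1/5+o(1)},\qquad\operatorname{Var}F_N\le\frac{2(K(x_0)-K(0))}{x_0}\le N^{9/25+o(1)}. \tag{21}$$

## 6. The lower bound

Suppose that $D_N\le N^{1/5-3\zeta}$ along a subsequence, for some small $\zeta>0$. We derive a contradiction. Fix a small constant $\theta>0$. Constants $c,C$ in this section do not depend on $\theta$, and $o(1)$ refers to $N\to\infty$ with $\theta$ fixed. Set
$$x_0=1/N,\quad\ell=N^{-1/5+\zeta},\quad\delta=\ell N^{-3\zeta},\quad\delta_1=\delta/\theta,\quad\epsilon_0=\theta^2\ell^2 .$$
For $\epsilon\in[\epsilon_0,2\epsilon_0]$,
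$$D_N+1=o(M\delta^2),\quad M\ell\delta_1^2=o(1),\quad\delta_1^2=o(M^{-2/3}),\quad N^\zeta/M=o(\ell^2\delta). \tag{22}$$

### 6.1 A random perturbation

Choose $n\asymp1/\ell$ disjoint intervals $I_j$ of length $\ell$ with $3I_j\subset J$. Fix a nonzero $\phi\in C_c^\infty(0,1)$ and put
$$\varphi_j(q)=\phi''\big((q-\min I_j)/\ell\big),\qquad a(q)=\sum_ja_j\varphi_j(q).$$
The $a_j$ are independent and uniform on $[-\delta,\delta]$. Write $\mathsf E$ for expectation over them.

By (S2) and (S3), $G''_{x_*+a}=O(\delta)$ on $J$. Convexity and two integrations by parts give
$$\mathcal P(x_*+a)-\mathcal P_*\le\tfrac{\beta^2}2\int aG_{x_*+a}\le C\ell^2\delta^2 .$$

Let $\mu''=(x_*'+a')1_{J_1}dq$. Its density is bounded below on $J_1$, since $a'=o(1)$. Let $\nu$ be the part outside $J_1$ of the measure of mass $1-x_0$ with profile $x_*\vee x_0$. Define
$$f(\epsilon,a)=\min_{\mu'}\Big\{g_\epsilon(\mu'+\mu'')+\tfrac{\beta^2}4N\epsilon_0W_2^2(\mu',\nu)\Big\}.$$
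Here $\mu'$ has the same mass as $\nu$, and $W_2^2$ is the quadratic transport cost. Varying an optimal coupling linearly, with its second marginal fixed, and applying Lemma 4 shows that a minimizer is carried by stable points.

By (2), $g_\epsilon\ge N\mathcal P_*-D_N$ and $f\le N\mathcal P_*+CN\ell^2\delta^2$. Thus $W_2(\mu',\nu)\le C\delta_1$. Since $\nu$ is supported at a positive distance from $J$,
$$\int(q_u-q_u^*)^2du\le C\delta_1^2,\qquad\mu'(J)\le C\delta_1^2,\qquad x=x_*+a+O(\delta_1^2)\ \text{ on }J. \tag{23}$$
Also $\partial_\epsilon f=\beta^2N\mathcal R/4$ almost everywhere. Integrating over $[\epsilon_0,2\epsilon_0]$, we can fix $\epsilon$ in that interval with
$$\mathsf E\mathcal R\le C\delta_1^2. \tag{24}$$

The function $f$ is convex in $(a_j)$. At each point it is touched from above by the smooth function obtained by freezing $\mu'$. Hence it is $C^{1,1}$, and with $y(q)=p(q)-q$,
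$$\sum_ja_j\partial_jf=\tfrac{\beta^2M}2\int ay\,dq. \tag{25}$$
We now estimate the mean of this quantity in two incompatible ways.

### 6.2 Small fluctuations imply a small response

Freeze $\mu'$, and let dots denote derivatives in $a_j$. Put $X_j=\frac{\beta^2M}2\int\varphi_jS_q\,dq$. Differentiating the equation for $\Phi$ and applying Itô's formula gives
$$X_j=\dot\Phi(0,0)+\beta\sqrt\epsilon\int\nabla\dot\Phi\cdot d\mathsf B,$$
$$\ddot g=x_0\operatorname{Var}\dot\Phi(0,0)+\epsilon\beta^2\,\mathbb E\int\big(x|\nabla\dot\Phi|^2+2\varphi_j\,m\cdot\nabla\dot\Phi\big)dq .$$
Thus, almost everywhere,
$$\partial_j^2f\le\operatorname{Var}X_j+C(M\ell\operatorname{Var}X_j)^{1/2}.$$
Since $\mu\ge c\,dq$ on $J$, we have $\sum_j\operatorname{Var}X_j\le CM^2\ell\mathcal R$. By (22) and (24), $\mathsf E\sum_j\partial_j^2f=o(M)$.

Integration by parts gives $\mathsf E[a_j\partial_jf]=\frac12\mathsf E[(\delta^2-a_j^2)\partial_j^2f]$. By (25),
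$$\mathsf E\int ay\,dq=o(\delta^2). \tag{26}$$

### 6.3 The cavity equation forces a large response

By convexity and (22), for every $a$,
$$\sum_ja_j\partial_jf\ge f(\epsilon,a)-f(\epsilon,0)\ge-D_N-C=-o(M\delta^2).$$
With probability at least $1/2$, we have $\mathcal R\le C\delta_1^2$ and $\int a^2\ge c\delta^2$. To contradict (26), it suffices to prove $\int ay\ge c\delta^2$ on this event.

On this event (R2) holds, by (22) and (23). Monotonicity, (23) and $q_u^*\le Cu$ give $q_u\le C(u+N^{-1/20})$. So Proposition 7 applies, with $\bar v\le C\delta_1^2$.

Write $\hat Q(q)=q+sy(q)$, which is strictly increasing, and $h=\hat x-x_*$. Then $\|h\|_1=\|Q-q^*\|_1\le C\delta_1$. By (S1)–(S3), on $J$,
$$G''=-B_{\hat x}h+\mathcal U,\qquad\mathcal U=A_{\hat x}-x_*B_{\hat x},\qquad\sup|\mathcal U|+\operatorname{TV}(\mathcal U)\le C\delta_1. \tag{27}$$

Call $I=I_j$ *good* if $\int_{3I}(|y|+|h|)\le N^\zeta\ell\delta$. The other intervals have total length $o(1)$, so they contribute $o(\delta^2)$ to both $\int a^2$ and $\int|ay|$. All sums below run over good intervals.

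The functions $y+q$ and $h+x_*$ are nondecreasing, and $N^\zeta\delta=o(\ell)$. Hence $|y|+|h|=o(\ell)$ on $2I$ for good $I$. By (27), $\gamma(x(q))=o(\ell)$ for $q\in I$.

Put $\mathcal G_I=\min_{k\in\mathbb R}\int_I|G(\hat Q(q))-k|\,dq$, with minimizer $k_I$. Since $\mu\ge c\,dq$ on $J$, equations (7) and (22) give
$$\sum_I\mathcal G_I\le C\epsilon\delta_1+O_\prec(\ell\delta_1^2+1/M)\le(C\theta+o(1))\,\ell^2\delta .$$

We next replace $\hat Q(q)$ by $q$. By (27), $\int_{2I}|G''|\le CN^\zeta\ell\delta$. Choose points in the first and last thirds of $I$ at which $|G\circ\hat Q-k_I|\le3\mathcal G_I/\ell$. The mean value theorem gives
$$\sup_{2I}|G'|\le C(\mathcal G_I/\ell^2+N^\zeta\ell\delta).$$
Since $\int_I|y|\le N^\zeta\ell\delta$, it follows that $\int_I|G-k_I|\le C\mathcal G_I+o(\ell^3\delta)$.

Integrate by parts twice, using $|a''|\le C\delta/\ell^2$. This gives $\sum_I|\int_IG''a|\le(C\theta+o(1))\delta^2$. Now use (27), the identity $\int_Ia=0$, and the fact that $B_{\hat x}\ge c$ is Lipschitz. We obtain
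$$\sum_I\Big|\int_Iha\Big|\le(C\theta+o(1))\,\delta^2. \tag{28}$$

Finally we compute $\int_Iha$ directly. Let $\mathsf a$ be the compactly supported primitive of $a1_I$. Since $d\hat x$ is the image of $dx$ under $\hat Q$,
$$\int_I(\hat x-x)a=-\int\big[\mathsf a(\hat Q(q))-\mathsf a(q)\big]d\mu=-s\int_Iay\,d\mu+O\Big(\frac\delta\ell\int_{2I}y^2d\mu\Big).$$
These errors sum to $O(\delta\delta_1^2/\ell)=o(\delta^2)$. On $I$ we have $d\mu=(\varrho_I+o(1))\,dq+d\mu'$ for a constant $\varrho_I\in[c,C]$. Combining this with (23) and (28) gives
$$\sum_I\Big|\int_Ia^2\,dq-s\varrho_I\int_Iay\,dq\Big|\le(C\theta+o(1))\,\delta^2 .$$
Thus $\int ay\,dq\ge(c-C\theta-o(1))\delta^2$. For small $\theta$, this contradicts (26).

Therefore $D_N\ge N^{1/5-o(1)}$. Together with (21), this gives $D_N=N^{1/5+o(1)}$ and $\operatorname{Var}F_N/D_N^2\le N^{-1/25+o(1)}$. Theorem 1 follows. ∎

The proof does not determine the factor $N^{o(1)}$. Its constants are not uniform in $\beta$, so it does not cover the ground-state energy.
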